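\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\gap}{\text{\tt gap}}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[The dynamical exponent of critical Ising exceeds two]{The dynamical exponent of critical Ising\\ on the square lattice exceeds two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Glauber dynamics for the critical Ising model on an $n\times n$ box is predicted to have inverse-gap $n^{z+o(1)}$ for a universal exponent $z$, which simulations place near $2.17$. Lubetzky and Sly showed that the inverse-gap is at most polynomial in $n$ and at least of order $n^{7/4}$. The best lower bound so far is $n^{2-o(1)}$. It is a general consequence of locality and reversibility, and it is sharp for the Gaussian free field.

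We prove that the planar Ising model is slower by a power of $n$. There is an absolute constant $z_0>2$ such that the inverse-gap is at least of order $n^{z_0}$ under any fixed, free or periodic boundary condition. On the infinite lattice, the inverse-gap is at least of order $(\beta_c-\beta)^{-z_0}$ as $\beta\uparrow\beta_c$. The proof builds a slow observable by conditioning the magnetization on random grids at all scales. Its main ingredient is that the influence of a block of spins, given a typical configuration on a line through it, is carried by rare events.
\end{abstract}
\maketitle

\section{Introduction}
The static critical exponents of the planar Ising model are known exactly. No such formula is available for its \emph{dynamical} exponent $z$, which measures how the Glauber dynamics slows down at the phase transition. One expects the relaxation time to be $n^{z+o(1)}$ for the critical model in a box of side-length $n$, and $\xi^{z+o(1)}$ for a nearly critical model with correlation length $\xi$. Lubetzky and Sly~\cite{LS} proved that $7/4\le z<\infty$, in the sense of upper and lower bounds on the inverse-gap, and posed the problem of finding the exponent.

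The value $2$ plays a special role in this problem. It is the exponent of the heat equation and of the Gaussian free field, and it is the value predicted for the Ising model in dimensions $d\geq4$. It is also a general speed limit: Masaoka, Soejima and Watanabe~\cite{MSW1,MSW2} showed that $z\ge2$ for local reversible dynamics of systems with power-law correlations. The theory of dynamical critical phenomena~\cite{HH} predicts that below four dimensions the Ising model has an anomalous exponent $z>2$. We prove this strict inequality in the plane.

\begin{maintheorem}\label{thm-1}
There is an absolute constant $z_0>2$ with the following property. Let $\gap^\tau_\Lambda$ be the spectral-gap of the continuous-time Glauber dynamics for the Ising model at $\beta_c=\frac12\log(1+\sqrt2)$ on a square box $\Lambda\subset\Z^2$ of side-length $n$, with any fixed, free or periodic boundary condition $\tau$. Then
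\[(\gap^\tau_\Lambda)^{-1}\ge c\,n^{z_0},\]
where $c>0$ depends only on an upper bound on the flip rates.
\end{maintheorem}

The same bound follows for the total-variation mixing time. We derive Theorem~\ref{thm-1} from an approximation result for arbitrary observables (Theorem~\ref{thm-smooth}).

\begin{remark*}
We do not determine $z$, nor do we show that $\log\gap^{-1}/\log n$ converges. The difference $z_0-2$ given by the proof is very small, and we have not computed it.
\end{remark*}

\subsection{Background and previous work}
The Ising measure $\mu_\Lambda^\tau$ at inverse-temperature $\beta$ gives $\sigma\in\{\pm1\}^\Lambda$ a weight proportional to $\exp(\beta\sum_{x\sim y}\sigma(x)\sigma(y))$, with the boundary edges treated according to $\tau$. The Glauber dynamics has generator
\[\mathcal Lf(\sigma)=\sum_xc(x,\sigma)\big(f(\sigma^x)-f(\sigma)\big),\]
where $\sigma^x$ is $\sigma$ flipped at $x$. The rates are positive, bounded, translation invariant, of finite range, and satisfy detailed balance. Heat-bath and Metropolis rates are examples. The spectral-gap is
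\begin{equation}\label{eq-gap}
\gap^\tau_\Lambda=\inf_f\frac{\cE(f)}{\var(f)},\qquad
\cE(f)=\frac12\sum_{x}\mu^\tau_\Lambda\Big[c(x,\sigma)\big(f(\sigma^x)-f(\sigma)\big)^2\Big].
\end{equation}

\subsubsection*{Predictions}
The conventional theory of critical slowdown makes the relaxation time proportional to the susceptibility, which would give $z=7/4$. Renormalization group expansions instead give $z>2$ below four dimensions; see~\cite{HH}. Nightingale and Bl\"ote~\cite{NB} obtained $z=2.1667(5)$ numerically.

\subsubsection*{Upper bounds}
The polynomial bound of~\cite{LS} combines block dynamics with the Russo-Seymour-Welsh estimates of Duminil-Copin, Hongler and Nolin~\cite{DHN}. Gheissari and Lubetzky~\cite{GL} treated the critical planar Potts models. Bauerschmidt and Dagallier~\cite{BD} proved a polynomial bound for the Ising model in dimensions $d\ge5$, using a correlation inequality of Ding, Song and Sun~\cite{DSS} that we also need.

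\subsubsection*{Lower bounds}
Taking $f$ in \eqref{eq-gap} to be the magnetization gives $z\ge7/4$. This argument goes back to Abe and Hatano~\cite{AH} and Halperin~\cite{Hal}, and it was carried out for all boundary conditions in~\cite{LS}. The inequality $z\ge2$ was conjectured by Isakov, Fendley, Ludwig, Trebst and Troyer~\cite{IFLTT}. It was proved in~\cite{MSW2}, the closest earlier work, in the form $\gap^{-1}\ge c(n/\log n)^2$ on the torus. That proof views the generator as a frustration-free Hamiltonian and applies an inequality of Gosset and Huang~\cite{GH}. It works equally in every dimension, including those in which $z=2$ is expected.

\subsection{Slowdown on the infinite lattice}
For $\beta\le\beta_c$ let $\mu_\beta$ be the unique Gibbs measure on $\Z^2$, and let $\gap(\beta)$ be the spectral-gap of the corresponding dynamics, with rates bounded uniformly in $\beta$. The correlation length is of order $(\beta_c-\beta)^{-1}$. Our bound holds for the two other standard definitions of $z$ as well.

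\begin{maintheorem}\label{thm-2}
The constant $z_0>2$ can be chosen so that, for some $c>0$:
\begin{enumerate}[(i)]
\item $\gap(\beta)^{-1}\ge c\,(\beta_c-\beta)^{-z_0}$ for all $0\le\beta<\beta_c$.
\item At $\beta_c$, the stationary dynamics $(\sigma_t)$ satisfies $\E[\sigma_0(0)\sigma_t(0)]\ge c\,t^{-1/(4z_0)}$ for all $t\ge1$.
\end{enumerate}
\end{maintheorem}

\subsection{Main techniques}
We start from the magnetization and smooth it one scale at a time. A single step replaces a function by its conditional expectation given the spins on a square grid of mesh $L$, averaged over the position of the grid. Consider the effect on the result of resampling a block of size $\ell\ll L$. The block meets the grid with probability of order $\ell/L$. When it does, its influence reaches distance $L$ with a random strength $\rho$, which depends on the spins of the line through the block. We show that $\|\rho\|_2\le C\ell/L$. These two factors reproduce the exponent $2$.

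The gain comes from the fact that $\|\rho\|_1=o(\ell/L)$. The second moment of $\rho$ is thus carried by rare configurations on the line, and as a result lines in different directions make almost orthogonal contributions. Averaging the grid over $m$ directions divides the energy by roughly $m$. Since this gain is repeated after every bounded number of scales, it changes the exponent. For a Gaussian field the linear response does not depend on the values on the line, and there is no such gain. A loosely similar link between singular energy densities and a walk dimension above $2$ is known for diffusions on fractals; see~\cite{KM}.

\section{Preliminaries}
Let $|\cdot|$ be the Euclidean norm, $B_r(x)=\{y\in\Z^2:|y-x|\le r\}$ and $B_r=B_r(0)$. The \emph{ring} of radius $r$ about $x$ is $B_{r+1}(x)\setminus B_r(x)$; it separates its inside from its outside. We write $\sigma_A$ for the restriction of $\sigma$ to $A$, and call a function \emph{local} if it depends on finitely many spins. Put $\mu=\mu_{\beta_c}$. The symbols $\E$, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_p$ refer to $\mu$, and $\|\cdot\|=\|\cdot\|_2$. Constants $C,c>0$ may change from line to line, and are absolute unless we indicate otherwise.

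\subsection{Single-site and block energies}
For a finite set $A$ let $E_Af=\E[f\mid\sigma_{A^c}]$ and $\nabla_A=1-E_A$. These are orthogonal projections, and $\|\nabla_Af\|$ increases with $A$. If $A,A'$ are disjoint and non-adjacent then $E_A$ and $E_{A'}$ commute. For local $f$ and $r\ge1$ define
\[\cD(f)=\sum_{x\in\Z^2}\E\big(f(\sigma^x)-f(\sigma)\big)^2,\qquad
e_r(f)^2=\frac1{r^2}\sum_{x\in\Z^2}\|\nabla_{B_r(x)}f\|^2 .\]
Single-site conditional probabilities are bounded below, so
\begin{equation}\label{eq-D-e}
\cD(f)\le Cr^2e_r(f)^2 .
\end{equation}

\subsection{The FK model and crossing estimates}
Recall that in a ferromagnetic Ising model with no field, $\cov(\sigma(x),\sigma(y))$ equals the probability that $x$ and $y$ are connected in the Fortuin-Kasteleyn (FK) representation. We use the following three results.

\begin{theorem}[\cite{DSS}]\label{thm-DSS}
In a ferromagnetic Ising model on a finite graph, with arbitrary site-dependent external fields, the covariance of two spins is at most their covariance with no field.
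\end{theorem}

\begin{theorem}[\cite{DHN}]\label{thm-DHN}
In the critical FK-Ising model on $[-2t,2t]^2\setminus(-t,t)^2$, under any boundary condition, the inner and outer boundaries are joined by an open path with probability at most $1-c$. Also, $c|x|^{-1/4}\le\E[\sigma(0)\sigma(x)]\le C|x|^{-1/4}$ for $x\ne0$.
\end{theorem}

\begin{theorem}\label{thm-cross}
Let discrete domains approximate a piecewise smooth quadrilateral as the mesh tends to $0$. Suppose that a conformal map onto the upper half-plane sends two opposite sides $I,O$ to $[1-u,1]$ and $[-\infty,0]$. At criticality:
\begin{enumerate}[(i)]
\item \textup{(\cite[Theorem~C]{CS})} In the FK-Ising model with $I,O$ wired and the other sides free, the probability of an open crossing from $I$ to $O$ tends to
\[\frac{\sqrt{1-\sqrt{1-u}}}{\sqrt{1-\sqrt u}+\sqrt{1-\sqrt{1-u}}}=O(u^{1/2}).\]
\item \textup{(\cite{Izy}, \cite[Theorem~1.1]{PW}; predicted in~\cite{BBK})} In the Ising model with minus on $I,O$ and plus on the other sides, the probability that the two interfaces leave $I$ and $O$ connected tends to $\int_0^uw/\int_0^1w=O(u^{5/3})$, where $w(s)=(s(1-s))^{2/3}/(1-s+s^2)^2$.
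\end{enumerate}
\end{theorem}

We need only the upper bounds, for a half-annulus whose radii have ratio $K\geq 2$ and whose circular arcs are $I,O$. In this case $u\le C/K$. In (i), the convention for linking the two wired arcs changes probabilities by a bounded factor. In (ii), a nearest-neighbor path of minuses from $I$ to $O$ implies the event in question. By monotonicity in the domain, these upper bounds are unaffected by moving the discrete boundary a bounded number of lattice steps.

\subsection{Influence in the presence of pinned spins}
Let $\Gamma$ be a finite set, whose spins we call \emph{pinned}, and let $\nu=\mu(\cdot\mid\sigma_\Gamma)$. For disjoint sets $I,O$ define
\[\Delta_\Gamma(I,O)=\sup\log\frac{\nu(\xi,\eta)\,\nu(\xi',\eta')}{\nu(\xi,\eta')\,\nu(\xi',\eta)},\qquad
\rho_\Gamma(I,O)=\tanh\big(\Delta_\Gamma(I,O)/4\big).\]
Here $\xi,\xi'$ are configurations on a finite subset of $I\setminus\Gamma$, and $\eta,\eta'$ on a finite subset of $O\setminus\Gamma$. We call $\rho_\Gamma(I,O)$ the \emph{influence}. It is a function of $\sigma_\Gamma$, and it is symmetric and increasing in the sets $I,O$. It equals Birkhoff's contraction coefficient of the matrix $\nu(\xi,\eta)$, and has the following standard properties (see \cite{Bir} and \cite[Chapter~3]{Sen}).
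\begin{enumerate}[(P1)]
\item Any two mixtures of the laws $\nu(\sigma_O\in\cdot\mid\sigma_I=\xi)$ have density ratio in $[e^{-\Delta},e^{\Delta}]$ and total-variation distance at most $\rho$.
\item If $S$ separates $I$ from $O$, then $\rho_\Gamma(I,O)\le\rho_\Gamma(I,S)\rho_\Gamma(S,O)$.
\item Suppose $I,O$ are non-adjacent and $O^c$ is finite, and let $D=(I\cup O\cup\Gamma)^c$. Then $\nu(\xi,\eta)$ may be replaced in the definition by the partition function $Z_D(\xi,\eta)$ of $D$ with boundary spins $\xi,\eta,\sigma_\Gamma$. So only pinned spins adjacent to $D$ matter, and $\Gamma$ may be infinite.
\end{enumerate}
For $a\ge1$ put $\rho_\Gamma(x;a,b)=\rho_\Gamma(B_a(x),B_b(x)^c)$ if $b\ge2a$, and $\rho_\Gamma(x;a,b)=1$ otherwise. This variable depends only on spins in $B_{b+1}(x)\setminus B_{a-1}(x)$. Applying (P2) to a ring gives
\begin{equation}\label{eq-submult}
\rho_\Gamma(x;a,b)\le\rho_\Gamma(x;a,s)\,\rho_\Gamma(x;s',b)\qquad\text{if } s+1\le s',\ s\le b,\ a\le s'.
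\end{equation}

The next lemma and its corollary hold for all $\beta\le\beta_c$, with uniform constants.

\begin{lemma}\label{lem-two-bounds}
In the setting of \textup{(P3)}, let $\phi$ be the FK probability that $I$ is connected to $O$ in the graph obtained by deleting $\Gamma$ and contracting each of $I,O$ to a vertex. Let $\pi$ be the probability of a path of minuses from $I$ to $O$ through $D$, in the Ising model on $D$ with boundary spins $\sigma_\Gamma$ on $\Gamma$ and minus elsewhere. Then
\[\rho_\Gamma(I,O)\le\frac{2\phi}{1+\phi^2}\qquad\text{and}\qquad\rho_\Gamma(I,O)\le\pi .\]
\end{lemma}
\begin{proof}
By monotonicity in boundary conditions, the function
\[(\xi,\eta)\mapsto\log\frac{Z_D(\xi,\eta)Z_D(-,-)}{Z_D(\xi,-)Z_D(-,\eta)}\]
is increasing. It therefore takes values in $[0,\Delta^*]$, where $\Delta^*$ is its value at $(+,+)$. Hence $\Delta\le2\Delta^*$ and $\rho\le\tanh(\Delta^*/2)$.

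In the contracted graph the pinned spins act as external fields. Choose fields at the vertices $I$ and $O$ so that the joint law of their spins $s,s'$ is proportional to $e^{\Delta^*ss'/4}$. Theorem~\ref{thm-DSS} gives $\tanh(\Delta^*/4)\le\phi$, and the first bound follows.

For the second bound we use the two-replica clusters of~\cite{CMR}. Let $\sigma,\sigma'$ be independent samples on $D$ with boundary conditions $(+,+)$ and $(-,-)$. Given $\sigma+\sigma'$, the variables $d=(\sigma-\sigma')/2$ form an Ising model on $\{\sigma\ne\sigma'\}$ with coupling $2\beta$, no field, and $d=1$ on $I$ and $O$. Changing the value on $O$ to $d=-1$ turns the total weight $Z_D(+,+)Z_D(-,-)$ into $Z_D(+,-)Z_D(-,+)$. Thus $e^{-\Delta^*}$ is the probability that $I$ and $O$ are not connected in the FK representation of $d$. Along such a connection $\sigma'=-1$, so $\tanh(\Delta^*/2)\le1-e^{-\Delta^*}\le\pi$.
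\end{proof}

The following is a ratio form of the spatial-mixing theorem of~\cite{LS}.

\begin{corollary}\label{cor-mix}
Suppose that $\dist(I,O)\ge s\ge1$ and that $I\setminus\Gamma$ can be covered by $N$ discs of radius $s$. Then $\Delta_\Gamma(I,O)\le CN$, whatever the set $\Gamma$ and its spins.
\end{corollary}
\begin{proof}
Split $I\setminus\Gamma$ into at most $CN$ pieces of diameter at most $s/20$. Change $\xi$ into $\xi'$ one piece at a time, treating the other pieces as pinned. It then suffices to bound $\Delta$ for a single piece. For bounded $s$ this is immediate. Otherwise, an annulus as in Theorem~\ref{thm-DHN} separates the piece from $O$. Enlarge the two sets to the inside and outside of this annulus. By the monotonicity of the FK model we have $\phi\le1-c$ in Lemma~\ref{lem-two-bounds}, and hence $\Delta\le C$.
\end{proof}

In particular, any two boundary conditions outside $B_{2r}(x)$ induce laws on $B_r(x)$ that are within a constant factor of each other. So if $F,G\ge0$ depend on $B_r(x)$ and on $B_{2r}(x)^c$ respectively, then
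\begin{equation}\label{eq-factor}
c\,\E F\,\E G\le\E[FG]\le C\,\E F\,\E G .
\end{equation}
Combining the corollary with \eqref{eq-submult}, we also get $c_0\in(0,1)$ such that
\begin{equation}\label{eq-poly}
\rho_\Gamma(x;a,b)\le C(a/b)^{c_0}\qquad\text{for all $\Gamma$ and $\sigma_\Gamma$}.
\end{equation}

\section{Anomalous slowdown at criticality}
We prove a more general statement than Theorem~\ref{thm-1}: any observable with small block energies up to scale $L$ is close to one that moves little in time $L^{2+\delta}$.

\begin{theorem}\label{thm-smooth}
There are absolute constants $\delta\in(0,1)$ and $C$ such that for every local $g$ and every $L\ge1$ there is a local $f$ with
\[\|f-g\|^2+L^{2+\delta}\,\cD(f)\le C\sup_{1\le r\le L}\frac Lr\,e_r(g)^2 .\]
Moreover, $f$ depends only on spins within distance $L$ of those on which $g$ depends, $\|f\|_\infty\le\|g\|_\infty$, and $f$ is odd in $\sigma$ if $g$ is.
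\end{theorem}

\begin{proof}[\emph{\textbf{Proof of Theorem~\ref{thm-1}}}]
Let $M_n=\sum_{x\in B_n}\sigma(x)$. By Theorem~\ref{thm-DHN}, $\|M_n\|^2\ge cn^{15/4}$ and $\|\nabla_{B_r(x)}M_n\|^2\le Cr^{15/4}$. For $r\le n$ the latter norm vanishes for all but $Cn^2$ sites $x$, so $e_r(M_n)^2\le Cn^2r^{7/4}$. For $1\le L\le n$, Theorem~\ref{thm-smooth} therefore gives an odd function $f$ of the spins in $B_{2n}$ with
\begin{equation}\label{eq-M}
\|f-M_n\|^2+L^{2+\delta}\cD(f)\le Cn^2L^{7/4}.
\end{equation}
Take $L$ to be a small constant multiple of $n$. For large $n$, the resulting function $f_n$ satisfies
\begin{equation}\label{eq-test}
\var_\mu(f_n)\ge cn^{15/4},\qquad\cD(f_n)\le Cn^{7/4-\delta},\qquad\|f_n\|_\infty\le Cn^2 .
\end{equation}
Center $\Lambda$ at the origin. By Corollary~\ref{cor-mix}, the marginals of $\mu$ and $\mu^\tau_\Lambda$ on $B_{n/5}$ are within a constant factor of each other. Using $f_{n/10}$ in \eqref{eq-gap} gives $\gap^\tau_\Lambda=O(n^{-2-\delta})$. Bounded $n$ is covered by taking $f$ to be a single spin.
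\end{proof}

\subsection{Influence along a line and proof of Theorem~\ref{thm-smooth}}
For $v\in\Z^2\setminus\{0\}$ let $\hat v=v/|v|$. A \emph{line with normal $v$} is a set $\{y\in\Z^2:s-1<y\cdot\hat v\le s\}$ with $s$ real. Its two sides are non-adjacent. The key static estimate is the following theorem, which is proved in Section~\ref{sec-line}.

\begin{theorem}\label{thm-line}
For every $v\in\Z^2\setminus\{0\}$ there are a number $\ell_0(v)$ and a function $\varepsilon_v$ tending to $0$ at infinity such that the following holds. If $\Gamma$ is a line with normal $v$, $b\ge a\ge\ell_0(v)$ and $\dist(x,\Gamma)\le a$, then
\[\|\rho_\Gamma(x;a,b)\|_2\le C\,\frac ab\qquad\text{and}\qquad\|\rho_\Gamma(x;a,b)\|_1\le\varepsilon_v\Big(\frac ba\Big)\frac ab .\]
The constant $C$ does not depend on $v$.
\end{theorem}

We also need to know that two transversal lines share little information.

\begin{lemma}\label{lem-transversal}
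For every $\theta>0$ there is $\kappa<1$ with the following property. Let $A_1,\dots,A_k$ be disjoint, non-adjacent annuli about $x$ with inner radii at least $1$. Let $U,V\subset\bigcup_jA_j$ satisfy $\dist(y,V)\ge\theta|y-x|$ for all $y\in U$. Suppose that, within $\bigcup_jA_j$, the local functions $F$ and $F'$ depend only on $\sigma_U$ and $\sigma_V$ respectively. Then
\[|\langle F,F'\rangle|\le\Big(\kappa^k\|F\|+\sum_{j=1}^k\|E_{A_j}F\|\Big)\|F'\| .\]
\end{lemma}
\begin{proof}
Nonzero orthogonal projections satisfy $\|P+Q\|=1+\|PQ\|$. Hence two $\sigma$-fields $\mathcal U,\mathcal V$ have maximal correlation at most $\kappa$ under a measure $\nu$ if and only if
\begin{equation}\label{eq-maxcor}
(1-\kappa)\var_\nu(f)\le\nu[\var_\nu(f\mid\mathcal U)]+\nu[\var_\nu(f\mid\mathcal V)]\qquad\text{for all }f.
\end{equation}
We first prove \eqref{eq-maxcor} when $\nu$ is the Ising measure on a single annulus $A$, of any size and with any boundary condition, and $\mathcal U,\mathcal V$ are generated by $\sigma_{U\cap A},\sigma_{V\cap A}$.

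Intersect $A$ with the rings of radii $1,b,b^2,\dots$ about $x$, where $b$ is a large absolute constant. Let $\mathcal G_0$ and $\mathcal G_1$ be generated by the even and the odd rings. Given one family, the rings of the other are independent. By \eqref{eq-poly}, changing one ring changes the law of each of its two neighbors by at most $1/4$ in total variation. So conditional expectation from either family to the other halves Lipschitz constants for the Hamming distance on rings. Applying this to eigenfunctions of the composition shows that $\mathcal G_0,\mathcal G_1$ have maximal correlation at most $1/2$.

Given $\mathcal G_i$, the pieces of $A$ cut out by its rings are independent. In each piece, Corollary~\ref{cor-mix} shows that the joint law of the spins on $U$ and $V$ is at least $c_\theta>0$ times the product of its marginals. Their maximal correlation is thus at most $1-c_\theta$, and this bound is preserved under independent products~\cite{Wit}. Therefore
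\[c_\theta\,\nu[\var_\nu(f\mid\mathcal G_i)]\le\nu[\var_\nu(f\mid\mathcal U)]+\nu[\var_\nu(f\mid\mathcal V)]\qquad(i=0,1).\]
Together, the last two paragraphs give \eqref{eq-maxcor} with $\kappa=1-c_\theta/4$.

Now let $\Pi=\prod_j\nabla_{A_j}$. The factors commute, so $\|F-\Pi F\|\le\sum_j\|E_{A_j}F\|$. Given the spins outside $\bigcup_jA_j$, the annuli are independent, and $\Pi F$ has mean zero in each of them. Taking the tensor product of the $k$ correlation bounds gives $|\langle\Pi F,F'\rangle|\le\kappa^k\|F\|\|F'\|$.
\end{proof}

\begin{proof}[\emph{\textbf{Proof of Theorem~\ref{thm-smooth}}}]
Let $v^\perp$ be the rotation of $v$ by a right angle. The random grid of mesh $L$ and direction $v$ is
\[\Gamma=\{y:y\cdot\hat v-u_1\in(-1,0]+L\Z\}\cup\{y:y\cdot\hat v^\perp-u_2\in(-1,0]+L\Z\},\]
where $u_1,u_2$ are independent and uniform on $[0,L)$. Its complement consists of mutually non-adjacent square cells. Let $P_\Gamma g=\E[g\mid\sigma_\Gamma]$, which is obtained from a local $g$ by applying $E_Q$ for finitely many cells $Q$. Let $\Phi_L^v$ be the average of $P_\Gamma$ over $u_1,u_2$. For an integer $m$ to be chosen later, set
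\[\Phi_L=\frac1m\sum_{j=0}^{m-1}\Phi_L^{(m,j)} .\]
Let $\ell_0=\ell_0(m)$ be a large power of $2$ that exceeds the thresholds in Theorem~\ref{thm-line} for the $2m$ normals involved. Let $\varepsilon$ be the maximum of the corresponding functions $\varepsilon_v$.

\begin{claim}\label{clm-block}
There is $K_1=K_1(m)\geq 1$ such that the following holds. Suppose that $\ell_0\le\ell\le L$ and $\ell\le r\le2L$, and that the local function $G$ does not depend on the spins in $B_r(x)$. Then
\[\|\nabla_{B_\ell(x)}\Phi_LG\|\le C\Big(\frac1{\sqrt m}+\one_{\{r\le K_1\ell\}}\Big)\frac{\ell^2}{Lr}\|G\|,\]
where $C$ does not depend on $m$.
\end{claim}
\begin{proof}
Assume $\|G\|=1$, and write $B=B_\ell(x)$ and $F_\Gamma=\nabla_BP_\Gamma G$. We have $F_\Gamma=0$ unless $\Gamma$ meets $B$, and each of the two families of lines meets $B$ with probability at most $3\ell/L$. This reasoning applies to any local $h$, and gives
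\begin{equation}\label{eq-trivial}
\|\nabla_B\Phi^v_Lh\|\le6(\ell/L)\|h\| .
\end{equation}
We may therefore assume $r>128\ell$.

\emph{Step 1: a pointwise bound.} Let $1\le a\le r/4$. As the pinned spins in $B_a(x)$ vary, the conditional laws of the spins outside $B_r(x)$ are different mixtures of the same laws, namely those given $\sigma_{B_{2a}(x)}$. By (P1) their ratios are at most $e^\Delta$, where $\Delta=\Delta_\Gamma(B_{2a}(x),B_r(x)^c)\le C$. Taking $a=\ell$ gives $|F_\Gamma|\le C\rho_\Gamma(x;2\ell,r)P_\Gamma|G|$. Taking $a=r/4$ gives $P_\Gamma|G|\le CW$, where $W=E_{B_{r/4}(x)}P_\Gamma|G|$. Thus
\begin{equation}\label{eq-pointwise}
|F_\Gamma|\le C\rho_\Gamma(x;2\ell,r/16)\,W,
\end{equation}
where $\|W\|\le1$ and $W$ does not depend on the spins in $B_{r/4}(x)$.

\emph{Step 2: one direction.} Suppose $B$ meets a line of the first family; the other case is symmetric. Let $s=\dist(x\cdot\hat v^\perp-u_2,L\Z)$, which is uniform on $[0,L/2]$ and independent of $u_1$, and put $t=(s\wedge r)/64$. If $t\ge4\ell$, then $\Gamma$ is a single line within $B_{t+1}(x)$. In that case \eqref{eq-submult}, \eqref{eq-poly} and Theorem~\ref{thm-line} give
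\[\|\rho_\Gamma(x;2\ell,r/16)\|\le C\,\frac\ell t\Big(\frac tr\Big)^{c_0}.\]
If $t<4\ell$, the same bound follows from \eqref{eq-poly} alone. By \eqref{eq-pointwise} and \eqref{eq-factor},
\begin{equation}\label{eq-F}
\|F_\Gamma\|\le C\,\frac\ell r\Big(\frac r{s\wedge r}\Big)^{1-c_0}.
\end{equation}
Averaging over $u_1,u_2$ and using $r\le2L$, we get
\begin{equation}\label{eq-diagonal}
\|\nabla_B\Phi^v_LG\|\le C\ell^2/(Lr).
\end{equation}
Fix a small $\gamma>0$. Call a grid that meets $B$ \emph{regular} if $s>\gamma r$. By \eqref{eq-F}, the other grids contribute at most $C\gamma^{c_0}\ell^2/(Lr)$ to the norm in \eqref{eq-diagonal}.

\emph{Step 3: two directions.} Let $\Gamma,\Gamma'$ be regular grids with different directions $v,v'$ from our list, and now put $t=\gamma r/64$. Fix a large integer $k$ and a large $R$, and let
\[A_j=B_{Rs_j}(x)\setminus B_{s_j}(x),\qquad s_j=100(2R)^jm\ell\qquad(1\le j\le k).\]
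Assume that $r/\ell$ is so large that $8Rs_k\le t$. Within $B_{t+1}(x)$ each grid is a single line meeting $B$, and the sine of the angle between the two lines is at least $1/(2m)$. The function $F_\Gamma$ depends only on the spins in $\Gamma\cup B_{\ell+1}(x)$, and similarly for $F_{\Gamma'}$. So Lemma~\ref{lem-transversal} applies to this pair with $\theta=1/(4m)$.

By \eqref{eq-pointwise} and \eqref{eq-submult},
\[|F_\Gamma|\le C\,\rho_\Gamma(x;2\ell,s_j/4)\;\rho_\Gamma(x;4s_j,Rs_j/4)\;\rho_\Gamma(x;4Rs_j,t)\;W .\]
Only the second influence depends on the spins in $A_j$. Applying Corollary~\ref{cor-mix} to the inner and outer boundaries of $A_j$ shows that $E_{A_j}$ of this factor is at most $C$ times its mean. Use the $L^1$ bound of Theorem~\ref{thm-line} for this factor, the $L^2$ bound for the other two, and \eqref{eq-factor}. This gives
\[\|E_{A_j}F_\Gamma\|\le C\,\frac\ell{s_j}\cdot\frac{\varepsilon(R/16)}R\cdot\frac{Rs_j}t=C\,\varepsilon(R/16)\,\frac\ell t .\]
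Also $\|F_\Gamma\|,\|F_{\Gamma'}\|\le C\ell/t$ by \eqref{eq-F}. Apply Lemma~\ref{lem-transversal}, average over both grids, and add the grids that are not regular. We obtain
\[\big|\langle\nabla_B\Phi_L^vG,\nabla_B\Phi_L^{v'}G\rangle\big|\le
C\Big(\gamma^{c_0}+\frac{\kappa^k+k\,\varepsilon(R/16)}{\gamma^2}\Big)\Big(\frac{\ell^2}{Lr}\Big)^2 .\]
Choose $\gamma$, then $k$, then $R$, so that the first parenthesis is at most $1/m$. These choices depend only on $m$, and they determine $K_1$. To finish, expand $\|\nabla_B\Phi_LG\|^2$ and use \eqref{eq-diagonal} for the $m$ diagonal terms.
\end{proof}

We now iterate over scales. For a power of two $L\ge\ell_0$, define
\[N_L(g)=\max\big\{\sqrt{L/r}\;e_r(g):\ \ell_0\le r\le4L,\ r\text{ a power of }2\big\}.\]
Let $K\ge8$, $L\ge K\ell_0$ and $\ell\in[\ell_0,4L/K]$ be powers of $2$. For each site $x$, write
\[g=\nabla_{B_\ell(x)}g+\sum_{r}\big(E_{B_r(x)}-E_{B_{2r}(x)}\big)g+E_{B_{4L}(x)}g,\]
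where $r$ runs over the powers of $2$ in $[\ell,2L]$. The operator $\Phi_L$ extends the range of dependence of a function by at most $2L$, so $\nabla_{B_\ell(x)}\Phi_L$ annihilates the last term. The term indexed by $r$ does not depend on $B_r(x)$, and its norm is at most $\|\nabla_{B_{2r}(x)}g\|$. Apply \eqref{eq-trivial} to the first term and Claim~\ref{clm-block} to the others. Summing over $x$ with Minkowski's inequality gives
\begin{align*}
e_\ell(\Phi_Lg)&\le C\,\frac\ell L\Big(e_\ell(g)+\sum_r\big(m^{-1/2}+\one_{\{r\le K_1\ell\}}\big)e_{2r}(g)\Big)\\
&\le C\,\frac\ell L\Big(m^{-1/2}+\sqrt{K_1\ell/L}\Big)N_L(g).
\end{align*}
Multiplying by $\sqrt{L/(K\ell)}$ and maximizing over $\ell\le4L/K$, we find
\[N_{L/K}(\Phi_Lg)\le\frac CK\Big(m^{-1/2}+\sqrt{K_1(m)/K}\Big)N_L(g).\]
Since $C$ is absolute, we can fix $m$ and then $K$ so that
\begin{equation}\label{eq-recursion}
N_{L/K}(\Phi_Lg)\le\frac1{2K}\,N_L(g).
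\end{equation}
From here on $m$, $K$ and $\ell_0$ are absolute constants.

The projections $E_Q$ onto different cells commute. Each cell has at least $cL^2$ sites and lies in $B_{2L}(x)$ for each of its sites $x$. Hence $\|g-P_\Gamma g\|^2\le\sum_Q\|\nabla_Qg\|^2\le Ce_{2L}(g)^2$, and so
\begin{equation}\label{eq-step}
\|g-\Phi_Lg\|\le CN_L(g).
\end{equation}

Finally, let $L\ge1$ be arbitrary. If $L<4\ell_0$, take $f=g$ and use \eqref{eq-D-e}. Otherwise let $J$ be the largest integer with $4\ell_0K^J\le L$, and put $L_j=\ell_0K^{J-j}$. Define $g_0=g$, $g_{j+1}=\Phi_{L_j}g_j$ and $f=g_J$. By \eqref{eq-recursion}, $N_{L_j}(g_j)\le(2K)^{-j}N_{L_0}(g)$. Summing \eqref{eq-step} over $j$ gives $\|f-g\|\le CN_{L_0}(g)$. By \eqref{eq-D-e},
\[\cD(f)\le Ce_{\ell_0}(g_J)^2\le C(2K)^{-2J}N_{L_0}(g)^2\le CL^{-2-\delta}N_{L_0}(g)^2,\qquad\delta=\frac{\log4}{\log K}.\]
This is the required inequality. The other assertions hold because $\sum_j2L_j\le L$ and each $\Phi_{L_j}$ is an average of conditional expectations that commute with the global spin flip.
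\end{proof}

\subsection{Proof of Theorem~\ref{thm-line} (moments of the influence along a line)}\label{sec-line}
Fix $v$ and let $H=\{y\in\Z^2:y\cdot v>0\}$. In this section, $\rho(x;a,b)$ without a subscript is the influence with pinned set $(x+H)^c$. Its law does not depend on $x\in\Z^2$.

It suffices to prove the two bounds for $\rho(0;a,b)$. Indeed, for a line $\Gamma$ the partition function in (P3) factors over the two sides. Since $\tanh$ is subadditive, $\rho_\Gamma(x;a,b)$ is at most the sum of the two one-sided influences. If $a\ge|v|+1$, each side has the form $x'\pm H$ for a site $x'$ with $|x'-x|\le2a$. For $b\ge12a$, the influence through that side can only increase when $(x;a,b)$ is replaced by $(x';3a,b/2)$. For $b<12a$ there is nothing to prove.

\subsubsection*{A worst-case bound}
By Lemma~\ref{lem-two-bounds} and Theorem~\ref{thm-cross}(i),
\[\limsup_{\ell\to\infty}\|\rho(0;\ell,K\ell)\|_\infty\le CK^{-1/2},\]
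where $C$ does not depend on $v$. Choose an absolute constant $K_*\geq2$ with $CK_*^{-1/2}<(2K_*)^{-2/5}$. Then choose $\ell_0=\ell_0(v)\ge10|v|$ so that $\|\rho(0;\ell,K_*\ell)\|_\infty\le(2K_*)^{-2/5}$ for all $\ell\ge\ell_0$. Iterating \eqref{eq-submult} gives
\begin{equation}\label{eq-sup}
\rho(x;a,b)\le C(a/b)^{2/5}\qquad(a\ge\ell_0),
\end{equation}
with an absolute constant $C$.

\subsubsection*{The second moment}
The idea is to reveal the spins one layer at a time. The total information gained about a distant target is bounded, and it is shared among order $K^2$ blocks, where $K$ is the ratio of scales. Define
\[q(K)=\sup_{\ell\ge\ell_0}\E\rho(0;\ell,K\ell)^2,\qquad Q(K)=\sup_{1\le K'\le K}K'^2q(K').\]
Then $1\le Q(K)\le K^2$, and we must show that $Q$ is bounded by an absolute constant.

Fix $K\ge32$ and $\ell\ge\ell_0$, and put $r=K\ell$. Choose positive integer multiples $w$ of $v^\perp$ and $w'$ of $v$ with $\ell\le|w|\le2\ell$ and $2\ell\le|w'|\le4\ell$. The dependence among the blocks of one layer is measured by
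\[S_x=\sum_{|j|\le K}\rho(x;2\ell,|j|\ell/8)\;\rho(x+jw;2\ell,|j|\ell/8)\ \ge1 .\]

\begin{claim}\label{clm-sum-rule}
For every integer $A\ge4$ there is $C_A$, depending only on $A$, such that
\[\E\rho(0;\ell,2Ar)^2\le\frac{C_A}K\,\E\big[\rho(0;2\ell,r)^2S_0\big]^{1/2}+Ce^{-cA}q(K/2).\]
\end{claim}
\begin{proof}
Let $N=\lfloor K/16\rfloor$ and $x_{ik}=iw+kw'$ for $0\le i,k<N$. These sites lie in $B_{r/2}$. Define the target and the pinned sets by
\[T=\{y\in B_{4Ar}:y\cdot\hat v\ge2r\},\qquad\Gamma_k=B_{10Ar}\setminus(kw'+H)\quad(0\le k\le N).\]
The sets $\Gamma_k$ increase, they stay at distance at least $r$ from $T$, and $B_{2\ell}(x_{ik})\subset\Gamma_{k+1}$. Let $\nu_k=\mu(\cdot\mid\sigma_{\Gamma_k})$, and write
\[\alpha_k(I,O)=\sum_\eta\nu_k(\sigma_O=\eta)\,\big\|\nu_k(\sigma_I\in\cdot\mid\sigma_O=\eta)-\nu_k(\sigma_I\in\cdot)\big\|_{\rm TV}.\]
Put $\alpha_{ik}=\alpha_k(B_{2\ell}(x_{ik}),T)$.

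\emph{Step 1: some block carries little information.} For a configuration $\eta$ on $T$, consider the martingale $X_k=\nu_k(\eta)/\mu(\eta)$. By Corollary~\ref{cor-mix}, $C_A^{-1}\le X_k\le C_A$.

Fix $k$, $\sigma_{\Gamma_k}$ and $\eta$. The ratio $Y=X_{k+1}/X_k$ is the density of $\nu_k(\cdot\mid\eta)$ with respect to $\nu_k$ on $\Gamma_{k+1}$. So there are functions $g_i$ of the spins in $B_{2\ell}(x_{ik})$, with $|g_i|\le1$, such that $\cov_{\nu_k}(Y,g_i)$ is twice the total-variation distance between these two laws on $B_{2\ell}(x_{ik})$. By (P1) and (P2),
\[\sum_j|\cov_{\nu_k}(g_i,g_j)|\le S_{x_{ik}} .\]
The covariance matrix of the $g_i$ is therefore at most the diagonal matrix with entries $S_{x_{ik}}$, as a quadratic form. This yields Selberg's form of Bessel's inequality,
\[\sum_i\frac{\cov_{\nu_k}(Y,g_i)^2}{S_{x_{ik}}}\le\var_{\nu_k}(Y)\le C_A\var_{\nu_k}(X_{k+1}).\]
Average over $\eta$ with the weights $\nu_k(\eta)\le C_A\mu(\eta)$, using Jensen's inequality on the left. Then take expectations and sum over $k$. Martingale increments are orthogonal, so $\sum_{i,k}\E[\alpha_{ik}^2/S_{x_{ik}}]\le C_A$. We can thus fix $i,k$ such that $x=x_{ik}$ satisfies $\E[\alpha_{ik}^2/S_x]\le C_AK^{-2}$.

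Since $T\subset B_r(x)^c$, we also have $\alpha_{ik}\le\rho(x;2\ell,r)$. By Cauchy--Schwarz and translation invariance,
\begin{equation}\label{eq-alpha}
\E\alpha_{ik}^2\le\E[\alpha_{ik}\,\rho(x;2\ell,r)]\le\frac{C_A}K\,\E\big[\rho(0;2\ell,r)^2S_0\big]^{1/2}.
\end{equation}

\emph{Step 2: from information to influence.} Let $R_j$ be the ring of radius $jr$ about $x$, and let $R_0$ be the ring of radius $2\ell-1$. Let $\xi$ and $\eta$ be configurations on the unpinned sites of $B_\ell(x)$ and of a finite subset of $B_{2Ar}(x)^c$. The Markov property gives
\[\frac{\nu_k(\xi,\eta)}{\nu_k(\xi)\nu_k(\eta)}-1=\cov_{\nu_k}\Big(\frac{\nu_k(\xi\mid\sigma_{R_0})}{\nu_k(\xi)},\ \frac{\nu_k(\eta\mid\sigma_{R_A})}{\nu_k(\eta)}\Big).\]
Both functions on the right are bounded by an absolute constant, by Corollary~\ref{cor-mix}. So the left side has absolute value at most $C\alpha_k(B_{2\ell}(x),R_A)$. Since $\rho\le1$, it follows that
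\[\rho(x;\ell,2Ar)\le C\alpha_k(B_{2\ell}(x),R_A).\]
Revealing first $T$ and then $R_A$ gives
\[\alpha_k(B_{2\ell}(x),R_A)\le\alpha_{ik}+\max_{\sigma_T}\rho_{\Gamma_k\cup T}(B_{2\ell}(x),R_A).\]
Once $\Gamma_k\cup T$ is pinned, the free sites of $B_{Ar+1}(x)$ lie in a strip of width $2r$ whose edge passes through $x$. The free part of each $R_j$, $1\le j\le A$, is then covered by a bounded number of discs of radius $r-1$. Corollary~\ref{cor-mix} gives $\rho_{\Gamma_k\cup T}(R_j,R_{j+1})\le1-c$. Also, $T$ does not meet $B_{r+1}(x)$. Hence, by (P2) and (P3),
\[\rho(x;\ell,2Ar)\le C\alpha_{ik}+Ce^{-cA}\rho(x;2\ell,r).\]
Square, take expectations and apply \eqref{eq-alpha}.
\end{proof}

We apply the claim twice, in the following form. Suppose that $D\ge1$ is a nondecreasing function and
\begin{equation}\label{eq-hyp}
\E\big[\rho(0;2\ell,r)^2S_0\big]\le D(K)Q(K)K^{-2}\qquad\text{for all }K\ge32,\ \ell\ge\ell_0 .
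\end{equation}
Fix $A$ to be a large absolute constant. Since $q(K/2)\le4Q(K)K^{-2}$, the claim gives
\[(2AK)^2q(2AK)\le C\sqrt{D(K)Q(K)}+\tfrac12Q(K)\qquad(K\geq32).\]
As $D$ and $Q$ are nondecreasing, we get $Q(K)\le C+C\sqrt{D(K)Q(K)}+\frac12Q(K)$ for all $K$. So \eqref{eq-hyp} implies $Q(K)\le CD(K)$.

First, \eqref{eq-sup} gives $S_0\le CK^{1/5}$. Thus \eqref{eq-hyp} holds with $D(K)=CK^{1/5}$, and
\begin{equation}\label{eq-apriori}
q(K)\le CK^{-9/5}.
\end{equation}
Next we bound the terms of $S_0$ one by one. Those with $|j|<32$ contribute at most $CQ(K)K^{-2}$ to \eqref{eq-hyp}. For $32\le|j|\le K$, put $s=|j|\ell/8$. By \eqref{eq-submult}, the $j$-th term contributes at most
\[\E\big[\rho(0;2\ell,s)^3\;\rho(jw;2\ell,s)\;\rho(0;64s,r)^2\big].\]
The three factors depend on the spins in $B_{s+1}$, $B_{s+1}(jw)$ and $B_{64s-1}^c$, where $8s\le|jw|\le16s$. So \eqref{eq-factor} applies. By \eqref{eq-sup}, \eqref{eq-apriori} and the definition of $Q$, the expectation is at most
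\[C\,|j|^{-2/5-9/5}\cdot|j|^{-9/10}\cdot j^2Q(K)K^{-2}=C|j|^{-11/10}Q(K)K^{-2}.\]
This is summable in $j$. Hence \eqref{eq-hyp} holds with $D$ an absolute constant, so $Q\le C$. This proves the $L^2$ bound.

\subsubsection*{The first moment}
We first show that, with positive probability, the pinned spins in an annulus make the influence across it unusually small.

\begin{claim}\label{clm-blocking}
For every $K_0\ge64$ there are $p>0$ and $s_0\ge1$, depending on $K_0$ and $v$, such that
\[\mu\big(\rho(0;s,K_0s)\le CK_0^{-5/3}\big)\ge p\qquad\text{for all }s\ge s_0 .\]
\end{claim}
\begin{proof}
Write $\rho=\rho(0;s,K_0s)$ and $D=H\cap(B_{K_0s}\setminus B_s)$. Let $\mathcal C$ be the event that a path of minuses crosses $H\cap(B_{K_0s/2}\setminus B_{2s})$ from its inner arc to its outer arc. By Lemma~\ref{lem-two-bounds}, $\rho$ is at most the probability of $\mathcal C$ in $D$ with minus on both arcs of $D$. By Corollary~\ref{cor-mix}, the spins on these arcs affect this probability by a bounded factor. So $\rho\le C\,E_D\one_{\mathcal C}$ for every configuration.

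Let $\tilde\mu$ be $\mu$ conditioned to be plus on $T=\{y\in B_{2K_0s}:y\cdot\hat v\le-s\}$. Since $T$ is disjoint from $D$, we have $\tilde\mu(\rho)\le C\tilde\mu(\mathcal C)$. On $\mathcal C$, a path of minuses crosses the half-annulus in $\{y\cdot\hat v>-s\}$ with center $-s\hat v$ and radii $4s$ and $K_0s/4$. The straight sides of this half-annulus carry plus spins, and putting minus on its arcs only increases the crossing probability. Theorem~\ref{thm-cross}(ii) thus gives $\tilde\mu(\mathcal C)\le CK_0^{-5/3}$ for large $s$.

By Markov's inequality, $\rho\le CK_0^{-5/3}$ with $\tilde\mu$-probability at least $1/2$. The variable $\rho$ depends only on spins adjacent to $D$, and these are at distance at least $s-1$ from $T$. By Corollary~\ref{cor-mix}, the density of $\tilde\mu$ with respect to $\mu$ on these spins is bounded in terms of $K_0$ alone.
\end{proof}

Fix $K_0\geq 64$ and an integer $k$. For $\ell\ge\ell_0$ and $1\le j\le k$, let $\mathcal B_j$ be the event of Claim~\ref{clm-blocking} at scale $s_j=(16K_0)^js_0\ell$. Put
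\[p_j=\mu(\mathcal B_j)\ge p,\qquad Y=\frac1k\sum_{j=1}^k\frac{\one_{\mathcal B_j}}{p_j}.\]
Let $\rho=\rho(0;\ell,K\ell)$, where $K\ge8K_0(16K_0)^ks_0$. By \eqref{eq-submult},
\[\rho\,\one_{\mathcal B_j}\le\rho(0;\ell,s_j/4)\cdot CK_0^{-5/3}\one_{\mathcal B_j}\cdot\rho(0;4K_0s_j,K\ell).\]
Using \eqref{eq-factor} and the $L^2$ bound, we get
\[\E[\rho\,\one_{\mathcal B_j}]\le C\,\frac\ell{s_j}\cdot K_0^{-5/3}p_j\cdot\frac{K_0s_j}{K\ell},\qquad\text{so}\qquad\E[\rho Y]\le\frac{CK_0^{-2/3}}K .\]
On the other hand, \eqref{eq-factor} shows that $\mathcal B_j$ has conditional probability at least $c_1p_j$ given the indicators of the earlier events, where $c_1>0$ is absolute. The indicators therefore dominate independent Bernoulli variables with means $c_1p_j$. Chebyshev's inequality gives $\mu(Y\le c_1/2)\le C/(kp)$. Consequently,
\[\E\rho\le\frac2{c_1}\E[\rho Y]+\|\rho\|\,\mu(Y\le c_1/2)^{1/2}\le\frac CK\Big(K_0^{-2/3}+(kp)^{-1/2}\Big),\]
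uniformly in $\ell\ge\ell_0$. Taking first $K_0$ and then $k$ large proves the $L^1$ bound, and completes the proof of Theorem~\ref{thm-line}.\qed

\section{Near-critical relaxation and the autocorrelation}
In this section we prove Theorem~\ref{thm-2} with $z_0=2+\delta/2$. Constants may now depend on the bound on the rates.

\subsection{The spectral-gap near $\beta_c$}
Let $\epsilon=\beta_c-\beta$. Using a single spin as a test function shows that $\gap(\beta)\le C$, so we may assume that $\epsilon$ is small. Put $n=\lfloor\epsilon^{-1}/\log(1/\epsilon)\rfloor$, and let $R$ be the density of $\mu_\beta$ with respect to $\mu$ on $B_{2n}$. We claim that for every fixed real $p\notin[0,1]$,
\begin{equation}\label{eq-density}
\E R^p\le C_p .
\end{equation}
Consider the torus of side $10nk$, with partition function $Z(\cdot)$, and place in it $k^2$ translates of $B_{2n}$ at spacing $10n$. By Corollary~\ref{cor-mix}, at both $\beta$ and $\beta_c$ the joint law of these discs is within a factor $C^{k^2}$ of the product of the infinite-volume marginals. Since $t\mapsto t^p$ is convex, Jensen's inequality applied to the density between the two torus measures gives
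\[\big(c_p\,\E R^p\big)^{k^2}\le\frac{Z(\beta_c-p\epsilon)\,Z(\beta_c)^{p-1}}{Z(\beta_c-\epsilon)^p}.\]
Let $k\to\infty$ and write $\psi$ for the limit of $\log Z$ per site. Then
\[\log\E R^p\le C_p+100n^2\big[\psi(\beta_c-p\epsilon)+(p-1)\psi(\beta_c)-p\,\psi(\beta_c-\epsilon)\big].\]
By Onsager's formula~\cite{Ons}, $\psi$ is continuously differentiable and $|\psi''(\beta_c+t)|\le C\log(1/|t|)$ for small $t\neq0$. So the bracket is at most $C_p\epsilon^2\log(1/\epsilon)$, and \eqref{eq-density} follows.

Now take $f=f_n$ from \eqref{eq-test}, and let $h=\sum_x(f(\sigma^x)-f(\sigma))^2\le Cn^6$. For $p\ge2$, H\"older's inequality and \eqref{eq-density}, with exponents $p$ and $1-p$, give
\[\mu_\beta(h)\le C_pn^{6/p}\mu(h)^{1-1/p},\qquad\mu(f^2)\le C_pn^{4/p}\mu_\beta(f^2)^{1-1/p}.\]
By \eqref{eq-test}, $\mu_\beta(h)\le C_pn^{7/4-\delta+6/p}$ and $\mu_\beta(f^2)\ge c_pn^{15/4-4/p}$. Since $f$ is odd, $\mu_\beta(f)=0$. Hence $\gap(\beta)\le C_pn^{-2-\delta+10/p}$, and the choice $p=40/\delta$ proves part~(i).

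\subsection{The critical autocorrelation}
Let $t\ge1$, $L=t^{1/(2+\delta)}$ and $n=AL$, where $A$ is a large constant. Take $f$ as in \eqref{eq-M}. The operator $1-e^{t\mathcal L}$ is nonnegative on $L^2(\mu)$, and is bounded above both by $1$ and by $-t\mathcal L$. Therefore
\[\langle M_n,(1-e^{t\mathcal L})M_n\rangle\le2\|M_n-f\|^2+Ct\,\cD(f)\le Cn^2L^{7/4}.\]
For large $A$ this is at most $\frac12\|M_n\|^2$, so $\|e^{t\mathcal L/2}M_n\|^2\ge cn^{15/4}$. By the triangle inequality and translation invariance,
\[\E[\sigma_0(0)\sigma_t(0)]=\|e^{t\mathcal L/2}\sigma(0)\|^2\ge|B_n|^{-2}\|e^{t\mathcal L/2}M_n\|^2\ge cn^{-1/4}\ge c\,t^{-1/(4z_0)} .\]
This proves part (ii).\qed

\section{Concluding remarks and open problems}
\begin{itemize}
\item The test function does not depend on the dynamics. Theorem~\ref{thm-1} therefore holds for every reversible dynamics that updates blocks of bounded diameter at bounded rates. It also gives a gap of $O(n^{-z_0})$ for the frustration-free quantum Hamiltonian associated with the critical Ising measure in~\cite{MSW2}.
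\item It remains open whether $\log\gap^{-1}/\log n$ converges. Even an explicit lower bound of reasonable size, such as $2.1$, would need a more efficient smoothing than ours.
\item We have shown that $\E\rho^2=O(K^{-2})$ and $\E\rho=o(K^{-1})$ for the influence across a ratio of scales $K$. It would be interesting to find the exponents of all the moments of $\rho$.
\item In three dimensions $z$ is again predicted to exceed $2$. Our argument relies on Corollary~\ref{cor-mix} and on the planar crossing formulas, and we know of no substitute for either in $\Z^3$. The question in~\cite{LS} of a polynomial upper bound in $\Z^3$ also appears to remain open.
\end{itemize}

\end{document}
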